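\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddb}{\tfrac{\sqrt{-1}}{2}\partial\bar\partial}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}

\title{On the decay of the regularity radius along minimal geodesics in Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colding and Naber showed that in a complete Ricci-flat $n$-manifold, the radius of bounded geometry decays along a minimal geodesic at most like a power of the distance to the endpoint. They conjectured that the exponent can be taken to be $1$. We disprove this conjecture in every dimension $n\ge7$. The optimal exponent is at least of order $\sqrt n$, and parabolic smoothing of the distance function shows that it is at most of order $n$. For $n\ge10$, even the quadratic curvature bound predicted by the conjecture fails, on simply connected manifolds.
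\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{regularity radius} of a complete Riemannian manifold $(M^n,g)$ at a point $p$ is
\[
r(p)\ :=\ \sup\{r>0:\ \inj(p)\ge r,\ \ |Rm|\le r^{-2}\ \text{on}\ B(p,r)\}.
\]
We call an exponent $\alpha$ \emph{admissible} in dimension $n$ if there is a constant $c=c(n,\alpha)>0$ such that
\begin{align}\label{eq:admissible}
\forall s\in(0,L],\quad r(\gamma(s))\ \ge\ c\left(\frac sL\right)^{\alpha}\min\{r(\gamma(L)),L\}
\end{align}
for every complete Ricci-flat manifold $M^n$ and every unit speed minimal geodesic $\gamma:[0,2L]\to M$. Let $\alpha_n$ be the infimum of the admissible exponents.

Colding and Naber \cite[Section 1.2]{CN} proved that $\alpha_n<\infty$. This is the effective form of their theorem that the regular part of a non-collapsed Einstein limit is convex. They observed that the Eguchi-Hanson metric rules out anything better than linear decay, and the first conjecture of that section asserts that $\alpha=1$ is admissible. In particular, curvature would blow up at most quadratically towards the end of a minimal geodesic. The application they proposed, to smooth tangent cones at infinity, was later established by Colding and Minicozzi \cite{CM} by another method.

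The qualitative theory has since been extended in several directions. Huang, Li and Wang \cite{HLW} carried the parabolic smoothing of distance functions over to Ricci shrinkers and proved the regular-convexity of their limits. Deng \cite{Deng} proved the H\"older continuity of tangent cones in $RCD(K,N)$ spaces, and Li and Wang \cite{LW} obtained regular-convexity for tangent flows of Ricci flow limits. On the rate in \eqref{eq:admissible}, we know of no improvement of the bounds $1\le\alpha_n<\infty$. Our first result is that the conjecture is false.

\begin{thm}[Failure of linear decay]\label{thm:lower}
For every $n\ge7$,
\[
\alpha_n\ \ge\ \frac12\left(1+\sqrt{\left\lfloor\frac{n-3}{2}\right\rfloor}\right)\ >\ 1.
\]
In particular, no exponent is admissible in all dimensions.
\end{thm}

In the examples behind this theorem, the regularity radius is determined by a short geodesic loop. One could still hope for the quadratic curvature bound, or for the conjecture on simply connected manifolds. Both fail.

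\begin{thm}[Superquadratic growth of curvature]\label{thm:curv}
Let $m\ge5$ and $\beta=\frac12\big(1+\sqrt{(m-1)/3}\big)>1$. There is $c=c(m)>0$ with the following property. For each $L\ge1$, the simply connected manifold $K_{\PP^1\times\PP^1}\times\CC^{m-3}$ carries a complete Ricci-flat K\"ahler metric and a unit speed minimal geodesic $\gamma$, defined on $[0,2L]$, such that $r(\gamma(L))\le1$ and
\[
\forall s\in[1,L],\quad |Rm|(\gamma(s))\ \ge\ c\left(\frac Ls\right)^{2\beta}r(\gamma(L))^{-2}.
\]
\end{thm}

Products with $\RR$ give such examples in every real dimension $n\ge10$. In the opposite direction, the exponent in \cite{CN} depends on $\ep$-regularity constants and is not given explicitly. We show that it can be taken linear in the dimension.

\begin{thm}[A linear bound for the exponent]\label{thm:upper}
There is a constant $C$, independent of $n$, such that along every unit speed minimal geodesic $\gamma:[0,2L]\to M$ in a complete Ricci-flat $n$-manifold,
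\[
\forall s\in(0,L],\quad r(\gamma(s))\ \ge\ \left(\frac{s}{2L}\right)^{Cn}r(\gamma(L)).
\]
Consequently $\alpha_n\le Cn$.
\end{thm}

\begin{remark}
Colding and Naber define bounded geometry with the sectional curvature in place of $|Rm|$. This changes $r$ by a dimensional factor and does not affect $\alpha_n$. As in their statement, the constant in \eqref{eq:admissible} may not depend on a lower volume bound. The variant in which it may is not decided here; see Section 5.
\end{remark}

Both bounds come from the idea at the center of \cite{CN} and \cite{HLW}: the Bochner formula controls the Hessian of a distance function in $L^2$ along a minimal geodesic, and this Hessian governs the spreading of nearby geodesics. Suppose that its eigenvalues normal to a ray in a Ricci-flat manifold are $a_1/s,\dots,a_{n-1}/s$. The Bochner formula then reads
\begin{align}\label{eq:riccati}
\sum_{i=1}^{n-1}\left(a_i-\frac12\right)^2\ =\ \frac{n-1}{4}.
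\end{align}
On a cone, every $a_i$ equals $1$. Directions in which the manifold opens like a paraboloid have $a_i=\frac12$ and contribute nothing, so the remaining exponents must compensate. We find this behavior along an axis of the Calabi-Yau metrics of Apostolov and Cifarelli \cite{AC}, where there are rays leaving the axis at a superlinear rate. We then modify the manifold so that the regularity radius along such a ray is proportional to the distance to the axis. A screw-motion quotient does this for Theorem \ref{thm:lower}. For Theorem \ref{thm:curv} we place a non-flat conical singularity along the axis and resolve it.

For Theorem \ref{thm:upper} we use the parabolic form of the estimate: after smoothing for time $\tau$, the derivative of the distance function along the geodesic differs from $1$ by $O(\tau)$ in $L^1$, compare \cite[Section 3.2]{HLW}. We apply this directly to the Nash entropy, without constructing Gromov-Hausdorff approximations, which lets us keep track of the dimension.

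Section 2 collects the tools. Theorem \ref{thm:upper} is proved in Section 3, and Theorems \ref{thm:lower} and \ref{thm:curv} in Section 4, which does not depend on Section 3. We use these conventions:
\begin{enumerate}
\item tensor norms are Hilbert-Schmidt norms, and $\square:=\partial_t-\Delta$;
\item in Section 3, $C$ denotes constants independent of $n$;
\item in Section 4, $a\asymp b$ means that $a/b$ lies between two positive constants depending only on the dimensions.
\end{enumerate}

\section{Background}

\subsection{Heat kernel and Nash entropy}

Let $M^n$ be complete with $Rc\ge0$, with heat kernel $H(p,q,\tau)$ and heat semigroup $P_\tau$. The Cheeger-Yau bound \cite{ChY}, the Li-Yau Harnack inequality \cite{LY} and the Laplacian comparison for $d_o:=d(o,\cdot)$ give
\begin{align}
H(p,q,\tau)\ &\ge\ (4\pi\tau)^{-n/2}e^{-d(p,q)^2/4\tau},\label{eq:CY}\\
H(p,q,1)\ &\le\ 2^{n/2}e^{d(q,q')^2/4}H(p,q',2),\label{eq:LY}\\
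P_\tau(d_o^2)\ &\le\ d_o^2+2n\tau.\label{eq:moment}
\end{align}
We use the pointed Nash entropy with the following sign:
\[
E(p,\tau)\ :=\ \int_MH\log H\,(p,q,\tau)\ dq+\frac n2\log(4\pi e\tau).
\]
It is invariant under parabolic rescaling. By \cite{Ni}, $E\ge0$ and
\begin{align}\label{eq:D}
D(p,\tau)\ :=\ \tau\partial_\tau E\ =\ \frac n2-\tau\int_M|\na_q\log H|^2H\ dq\ \in\ \left[0,\frac n2\right].
\end{align}
The Gaussian bounds of \cite{LY} and the estimate $\tau|\na\log H|^2\le C(n)(1+d^2/\tau)$ of \cite{Kot} justify the differentiations under the integral sign and the integrations by parts below.

\subsection{K\"ahler metrics on products of cones}

We consider two kinds of cones of complex dimension $k$. The first is $\CC^k\setminus\{0\}$, with base $B=\PP^{k-1}$. The second is the complement $K_B^\times$ of the zero section in the canonical bundle of a K\"ahler-Einstein Fano manifold $B$ of dimension $k-1$. Each carries a Ricci-flat cone metric
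\[
d\rho^2+\rho^2(\theta^2+g_B),\qquad d\theta=2\omega_B,
\]
with K\"ahler form $\ddb\rho^2$. In the second case, $\rho^{2k}$ is the squared norm of a Hermitian metric on $K_B$, and the volume form extends to a smooth positive volume form on $K_B$; see \cite{Cal}. Note that $K_{\PP^{k-1}}^\times=(\CC^k\setminus\{0\})/\mathbb Z_k$.

Take two such cones, of dimensions $k$ and $l$, and put $m=k+l$ and $t_i=\log\rho_i^2$. Let $\varphi(t_1,t_2)$ have positive definite Hessian $(\varphi_{ij})$ and positive partial derivatives $\mu_i=\partial\varphi/\partial t_i$. On the product of the cones, $\omega_\varphi:=\ddb\varphi$ is the K\"ahler form of
\begin{align}\label{eq:ansatz}
g_\varphi\ =\ \sum_{i,j}\varphi_{ij}\left(\tfrac14dt_i\,dt_j+\theta_i\theta_j\right)+\mu_1g_{B_1}+\mu_2g_{B_2}.
\end{align}
Comparing its volume form with that of the product metric, $\varphi=e^{t_1}+e^{t_2}$, we see that $g_\varphi$ is Ricci-flat if
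\begin{align}\label{eq:MA}
\mu_1^{k-1}\mu_2^{l-1}\det(\varphi_{ij})\ =\ \kappa\,e^{kt_1+lt_2}
\end{align}
for a constant $\kappa>0$. This equation involves the bases $B_i$ only through their dimensions.

We need the following standard existence result; see \cite{CY} and \cite{TY}, and \cite[Section 2]{WY} for the quasi-coordinates used in its proof.

\begin{thm}\label{thm:CY}
Let $(Z,\omega)$ be a complete K\"ahler manifold of dimension $m$. Suppose that its curvature and a function $f$ are bounded together with all covariant derivatives. For each $\ep\in(0,1]$ the equation
\[
(\omega+\ddb\psi)^m\ =\ e^{f+\ep\psi}\omega^m
\]
has a unique solution $\psi$ which is bounded with all derivatives and for which $\omega+\ddb\psi$ is uniformly equivalent to $\omega$. The equivalence constant and the derivative bounds depend only on $(Z,\omega)$, $f$ and an upper bound for $\sup|\psi|$.
\end{thm}

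We also use a consequence of Savin's small perturbation theorem \cite{Sav}. If smooth plurisubharmonic solutions of $\det(w_{i\bar j})=1$ converge uniformly on a ball to a smooth solution, then they converge smoothly on smaller balls.

\section{Parabolic smoothing and the upper bound}

In this section $M^n$ is complete and Ricci-flat. Taking a product with a Euclidean factor, we may assume $n\ge3$.

\subsection{The entropy along a minimal geodesic}

The first lemma is a form of the dimensional gradient estimate of Bakry and Ledoux \cite{BL}. For $b=0$ it contains the static case of Bamler's gradient bound for the Nash entropy \cite{Bam}. Heat entropy has also been used recently under lower Ricci bounds in \cite{Ge} and \cite{Ren}.

\begin{lem}\label{lem:bochner}
Fix $p$ and $\tau$, and put $u=\log H(p,\cdot,\tau)$. For a Lipschitz function $b$ let $h_t=P_t(u+b)$. Then, at the point $p$,
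\[
|\na E(\cdot,\tau)+\na P_\tau b|^2+2\int_0^\tau P_{\tau-t}\left|\Hess h_t+\frac{g}{2\tau}\right|^2dt\ \le\ P_\tau|\na b|^2+\frac{D(p,\tau)}{\tau}.
\]
\end{lem}

\begin{proof}
Integrating $\square|\na h_t|^2=-2|\Hess h_t|^2$ against the heat kernel gives
\[
|\na h_\tau|^2+2\int_0^\tau P_{\tau-t}|\Hess h_t|^2\,dt\ \le\ P_\tau|\na h_0|^2.
\]
This is standard for compactly supported initial data. It extends to $h_0$, whose gradient grows at most linearly, by cutting off and using Fatou's lemma. At $p$ we have
\[
P_{\tau-t}\Delta h_t\ =\ \Delta h_\tau\ =\ -P_\tau\langle\na u,\na h_0\rangle.
\]
So when $\Hess h_t$ is replaced by $\Hess h_t+g/2\tau$, the right-hand side becomes
\[
P_\tau|\na h_0|^2-2P_\tau\langle\na u,\na h_0\rangle+\frac n{2\tau}\ =\ P_\tau|\na b|^2+\frac n{2\tau}-P_\tau|\na u|^2.
\]
The last two terms add up to $D/\tau$ by \eqref{eq:D}. Finally $\na P_\tau u=\na E$ at $p$, because $\int\na_pH\,dq=0$.
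\end{proof}

\begin{prop}\label{prop:propagation}
Let $\gamma:[0,2L]\to M$ be a unit speed minimal geodesic, and let $0<s_1<s_2\le\min\{2s_1,L\}$. For all $\tau_0,\Lambda>0$,
\[
E(\gamma(s_1),e^{-2\Lambda}\tau_0)\ \le\ E(\gamma(s_2),\tau_0)+\frac{2n}{\Lambda}.
\]
\end{prop}

\begin{proof}
Let $b=d_{\gamma(0)}$, so that $b\ge2L-d_{\gamma(2L)}$. By \eqref{eq:moment} and Jensen's inequality, $P_\tau d_o\le d_o+n\tau/d_o$. Hence
\[
s-\frac{n\tau}{2L-s}\ \le\ P_\tau b(\gamma(s))\ \le\ s+\frac{n\tau}s.
\]
Put $a=\partial_s\big(P_\tau b(\gamma(s))\big)\in[-1,1]$ and $Q=(1-a)/\tau$. For every fixed $\tau$ we obtain
\begin{align}\label{eq:smoothing}
\int_{s_1}^{s_2}Q\,ds\ \le\ \frac n{s_1}+\frac n{2L-s_2}\ \le\ \frac{2n}{s_1}.
\end{align}

Write $\lambda=\log\tau$ and $\mathcal E(s,\lambda)=E(\gamma(s),\tau)$. Applied to $\xi b$, Lemma \ref{lem:bochner} gives
\[
\forall\xi\in\RR,\quad(\mathcal E_s+\xi a)^2\ \le\ \xi^2+\mathcal E_\lambda/\tau.
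\]
Taking the discriminant in $\xi$, we find
\[
\mathcal E_s^2\ \le\ (1-a^2)\,\mathcal E_\lambda/\tau\ \le\ 2Q\,\mathcal E_\lambda.
\]
Now move along the segment from $(s_2,\lambda)$ to $(s_1,\lambda-\Lambda)$, with parameter $s_2-s$. The derivative of $\mathcal E$ is at most
\[
\sqrt{2Q\mathcal E_\lambda}-\frac{\Lambda}{s_2-s_1}\mathcal E_\lambda\ \le\ \frac{(s_2-s_1)Q}{2\Lambda}\ \le\ \frac{s_1Q}{2\Lambda}.
\]
For $\lambda\in[\log\tau_0-\Lambda,\log\tau_0]$, these segments fill a parallelogram inside the rectangle $[s_1,s_2]\times[\log\tau_0-2\Lambda,\log\tau_0]$. By \eqref{eq:smoothing}, the average over such $\lambda$ of $\mathcal E(s_1,\lambda-\Lambda)-\mathcal E(s_2,\lambda)$ is at most
\[
\frac1\Lambda\cdot\frac{s_1}{2\Lambda}\cdot2\Lambda\cdot\frac{2n}{s_1}\ =\ \frac{2n}\Lambda.
\]
Since $\mathcal E$ is nondecreasing in $\lambda$, the proposition follows.
\end{proof}

\subsection{Entropy and the regularity radius}

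It is well known that small entropy is equivalent to regularity \cite{An,HN,Bam}. We need to know how the constants depend on $n$, so we include a proof.

\begin{lem}\label{lem:reg}
There are constants $\ep_0,C>0$, independent of $n$, such that:
\begin{enumerate}
\item[(i)] if $E(p,\tau)\le2\ep_0$, then $r(p)^2\ge C^{-1}n^{-5}\tau$;
\item[(ii)] if $r(p)^2\ge Cn^3\tau$, then $E(p,\tau)\le\ep_0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{\textbf{Step 1: A local estimate.}} Let $\tau\in[1,2]$ and $i_0\le2$. Suppose that a tensor $S$ on $B(p,2n)\times(0,\tau]$ satisfies
\[
\square|\na^iS|^2\ \le\ -2|\na^{i+1}S|^2+C\sum_{j\le i}|\na^jS|^2\qquad(0\le i\le i_0).
\]
We claim that
\begin{align}\label{eq:local}
\sum_{i\le i_0}|\na^iS|^2(p,\tau)\ \le\ C\int_0^\tau P_{\tau-t}\big(\mathbf 1_{B(p,2n)}|S|^2\big)(p)\,dt.
\end{align}
Let $\chi=\chi_1(d_p/n)\chi_2(t)$, where $\chi_1,\chi_2$ are fixed smooth functions with values in $[0,1]$. We take $\chi_1$ nonincreasing, equal to $1$ on $[0,1]$ and supported in $[0,2)$, and we take $\chi_2=0$ for $t\le\frac12$ and $\chi_2=1$ for $t\ge1$. Then $|\na\chi|\le C$, and the Laplacian comparison gives $\square\chi\le C$ in the sense of distributions. Therefore, on $B(p,2n)$,
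\[
\square\big(\chi^{2i+2}|\na^iS|^2\big)\ \le\ -\chi^{2i+2}|\na^{i+1}S|^2+C\sum_{j\le i}\chi^{2j}|\na^jS|^2.
\]
For a small constant $a>0$, the function $U=\sum_{i\le i_0}a^i\chi^{2i+2}|\na^iS|^2$ thus satisfies $\square U\le C\mathbf 1_{B(p,2n)}|S|^2$. Integration against $H(p,\cdot,\tau-t)$ proves \eqref{eq:local}.

\emph{\textbf{Step 2: Entropy controls curvature.}} We show that
\begin{align}\label{eq:RmE}
|Rm|\le1\ \text{on}\ B(p,6n)\quad\Longrightarrow\quad|Rm|^2(p)\ \le\ C_1E(p,2),
\end{align}
with $C_1$ independent of $n$. Write $S*S'$ for a sum of boundedly many contractions in which indices of $S$ are paired only with indices of $S'$. Then $|S*S'|\le C|S||S'|$. Since $Rc$ and $\operatorname{div}Rm$ vanish,
\[
\Delta Rm=Rm*Rm,\qquad[\na,\Delta]S=Rm*\na S.
\]
Apply \eqref{eq:local} to $S=Rm$ with varying centers, first with $i_0=1$ and then with $i_0=2$. This gives $|\na Rm|\le C$ on $B(p,4n)$ and $|\na^2Rm|\le C$ on $B(p,2n)$.

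For $\tau\in[1,2]$, take $b=0$ in Lemma \ref{lem:bochner} and put $T=\Hess h_t+g/2\tau$. Both summands solve the Lichnerowicz heat equation, so $\square T=Rm*T$. By \eqref{eq:local} and Lemma \ref{lem:bochner},
\[
|\na h_\tau|^2+|T|^2+|\na^2T|^2\ \le\ CD(p,\tau)\quad\text{at }(p,\tau).
\]
Up to the sign convention for curvature, the Ricci identity says that $\na_iT_{jk}-\na_jT_{ik}=R_{ijkl}\na_lh_\tau$. We differentiate it and substitute $\Hess h_\tau=T-g/2\tau$ to get
\[
\frac{|Rm|}{2\tau}\ \le\ 2|\na^2T|+|\na Rm||\na h_\tau|+|Rm||T|.
\]
Hence $|Rm|^2(p)\le CD(p,\tau)$. Integrating against $d\tau/\tau$ over $[1,2]$ yields \eqref{eq:RmE}. We fix $\ep_0=\min\{1/10,1/(50C_1)\}$.

\emph{\textbf{Step 3: Proof of (i).}} Rescale so that $\tau=1$. By Lemma \ref{lem:bochner}, $|\na E|^2\le n/2$. So $E(\cdot,1)\le3\ep_0$ on $B(p,\rho)$, where $\rho=\ep_0/\sqrt n$. Let $A^2$ be the maximum of $(\rho-d_p)^2|Rm|$ on this ball, attained at $q$, and put $K=|Rm|(q)$.

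Suppose $A\ge6n$. Then $K\ge1$, and the metric $4Kg$ has $|Rm|\le1$ on its ball of radius $6n$ about $q$, with $|Rm|(q)=\frac14$. By \eqref{eq:RmE}, $\frac1{16}\le C_1E(q,1/2K)\le3C_1\ep_0$, a contradiction. Thus $A<6n$, and $|Rm|\le R^{-2}$ on $B(p,R)$ for $R=\rho/12n$.

To bound the injectivity radius, write $H=H(p,\cdot,1)$ and $\Gamma=(4\pi)^{-n/2}e^{-d_p^2/4}$. Then
\begin{align}\label{eq:EGamma}
E(p,1)\ =\ \int H\log\frac H\Gamma+\frac14\left(2n-\int d_p^2H\right).
\end{align}
By \eqref{eq:moment} and Jensen's inequality, $E(p,1)\ge-\log\int\Gamma$.

Suppose that $\iota:=\inj(p)<R/100n$. The map $\exp_p$ is nonsingular on the ball of radius $R$, with Jacobian at most $1$. By Klingenberg's lemma there is a geodesic loop of length $2\iota$ at $p$. Put $\sigma=20n\iota$. A minimal geodesic from $p$ of length less than $\sigma$ can be lifted through $\exp_p$ starting from either end of the lifted loop. So each point of $B(p,\sigma)$ has two preimages of norm less than $\sigma+2\iota$. With $\omega_n$ the volume of the Euclidean unit ball,
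\[
\Vol B(p,\sigma)\ \le\ \tfrac12\left(1+\tfrac1{10n}\right)^n\omega_n\sigma^n\ \le\ 0.56\,\omega_n\sigma^n.
\]
By the Bishop-Gromov comparison, the same bound holds for all larger radii. The layer-cake formula gives $\int\Gamma\le0.56+\sigma^n\le0.6$, and so $E(p,1)>\frac12>2\ep_0$. This contradiction shows that $r(p)\ge R/100n$, which is (i).

\emph{\textbf{Step 4: Proof of (ii).}} Again let $\tau=1$, and let $2n\le R\le r(p)$. In normal coordinates $z$ on $B(p,R)$, the volume density is at least $1-n|z|^2/R^2$. This expression is negative for $|z|\ge R$. Computing Gaussian moments on $\RR^n$, we therefore get
\[
\eta:=1-\int\Gamma\le\frac{2n^2}{R^2},\qquad\eta':=2n-\int d_p^2\,\Gamma\le\frac{4n^2(n+2)}{R^2},
\]
as well as $\int e^{-d_p^2/2}\ge\frac12(2\pi)^{n/2}$. By \eqref{eq:LY},
\[
H(q)\,e^{-d_p(q')^2/2}\ \le\ 2^{n/2}e^{d_p(q)^2/2}H(p,q',2).
\]
Integrating in $q'$ and using \eqref{eq:CY}, we find $0\le\log(H/\Gamma)\le n+d_p^2$. Hence
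\[
\int\Gamma\log\frac H\Gamma\le\int(H-\Gamma)=\eta,\qquad\int(H-\Gamma)\log\frac H\Gamma\le n\eta+\eta'.
\]
Now \eqref{eq:EGamma} gives $E(p,1)\le(n+1)\eta+\frac54\eta'\le Cn^3R^{-2}$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may assume that $M\ne\RR^n$, so that $r$ is finite. Let $s_1<s_2\le\min\{2s_1,L\}$. By Lemma \ref{lem:reg}(ii), $E(\gamma(s_2),\tau_0)\le\ep_0$ for $\tau_0=r(\gamma(s_2))^2/Cn^3$. Proposition \ref{prop:propagation} with $\Lambda=2n/\ep_0$ gives $E(\gamma(s_1),e^{-2\Lambda}\tau_0)\le2\ep_0$. By Lemma \ref{lem:reg}(i),
\[
r(\gamma(s_1))\ \ge\ C^{-1}n^{-4}e^{-2n/\ep_0}\,r(\gamma(s_2))\ \ge\ 2^{-C'n}\,r(\gamma(s_2)),
\]
with $C'$ independent of $n$. One passes from $L$ to $s$ in at most $\log_2(2L/s)$ such steps.
\end{proof}

\section{Superlinear spreading of minimal geodesics}

\subsection{An explicit metric and its rays}

We first solve \eqref{eq:MA} by separation of variables. This is an instance of the Hamiltonian $2$-form ansatz of \cite{ACG}. For $k=1$ it gives the $U(1)\times U(m-1)$-invariant metric of Apostolov and Cifarelli \cite{AC}, studied further by Min \cite{Min}; see \cite{Cif} for related metrics over Fano bases. We claim no novelty for the formulas, but we verify them since we use their exact form.

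Fix $k\ge1$ and $l\ge2$, and let $m=k+l$. For $x,y\ge0$ put $W=1+x+y$ and
\begin{align*}
F(x)&=\int_0^x\xi^{k-1}(1+\xi)^{l-1}d\xi,&X&=F/F',\\
G(y)&=\int_0^y\xi^{l-1}(1+\xi)^{k-1}d\xi,&Y&=G/G'.
\end{align*}
The rational functions $X/x$ and $Y/y$ are smooth and positive on $[0,\infty)$. We have $X/x=1/k$ at $x=0$, and $Y/y=1/(m-1)+O(1/y)$ at infinity. Differentiating $xF'$, $yG'$ and $(1+y)G'$ shows that
\begin{align}\label{eq:XY}
\frac x{m-1}\le X\le\frac xk,\qquad\frac y{m-1}\le Y\le\frac yl,\qquad Y\le\frac{1+y}k.
\end{align}
With $A(x,y)=\int_0^x\xi X(\xi)^{-1}d\xi-\int_0^y\xi Y(\xi)^{-1}d\xi$, define
\begin{align}\label{eq:coordinates}
\begin{aligned}
kt_1&=\log F(x)+A,&\qquad\mu_1&=kx(1+y),\\
lt_2&=\log G(y)-A,&\mu_2&=ly(1+x).
\end{aligned}
\end{align}

\begin{lem}\label{lem:model}
These formulas define a solution $\varphi$ of \eqref{eq:MA} on $\RR^2$, with gradient $(\mu_1,\mu_2)$ and gradient image $(0,\infty)^2$. It is a real analytic function of $(\rho_1^2,\rho_2^2)\in[0,\infty)^2$, and
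\begin{align}\label{eq:metric}
g_\varphi\ =\ \frac W4\left(\frac{dx^2}X+\frac{dy^2}Y\right)+\frac XW\sigma_1^2+\frac YW\sigma_2^2+\mu_1g_{B_1}+\mu_2g_{B_2},
\end{align}
where $\sigma_1=k(1+y)\theta_1+ly\theta_2$ and $\sigma_2=kx\theta_1+l(1+x)\theta_2$. For the cones $\CC^k\setminus\{0\}$ and $\CC^l\setminus\{0\}$, it extends to a complete Ricci-flat K\"ahler metric on $\CC^m$.
\end{lem}

\begin{proof}
We have
\[
k\,dt_1=\frac{1+x}Xdx-\frac yYdy,\qquad l\,dt_2=-\frac xXdx+\frac{1+y}Ydy.
\]
The Jacobians of $(t_1,t_2)$ and of $(\mu_1,\mu_2)$ with respect to $(x,y)$ are $W/(klXY)$ and $klW$.

On a level curve of $kt_1+lt_2=\log(FG)$, the variable $y$ decreases from $\infty$ to $0$ as $x$ increases from $0$ to $\infty$, and $t_1$ increases strictly from $-\infty$ to $\infty$. So $(x,y)\mapsto(t_1,t_2)$ is a diffeomorphism of $(0,\infty)^2$ onto $\RR^2$. Similarly, using $\mu_2/l-\mu_1/k=y-x$, we see that $(x,y)\mapsto(\mu_1,\mu_2)$ is a diffeomorphism of $(0,\infty)^2$ onto itself.

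A direct multiplication gives
\[
d\mu_1\otimes dt_1+d\mu_2\otimes dt_2\ =\ W\left(\frac{dx^2}X+\frac{dy^2}Y\right).
\]
This tensor is symmetric and positive definite. Hence $\mu_1dt_1+\mu_2dt_2=d\varphi$ for a strictly convex function $\varphi$. Moreover, $\varphi_{ij}$ is the inner product of $d\mu_i$ and $d\mu_j$ with respect to this tensor:
\begin{align}\label{eq:phiij}
\varphi_{ij}\ =\ \frac XW\,\partial_x\mu_i\,\partial_x\mu_j+\frac YW\,\partial_y\mu_i\,\partial_y\mu_j.
\end{align}
This proves \eqref{eq:metric}. The two Jacobians give $\det(\varphi_{ij})=(kl)^2XY$. Since $\mu_1^{k-1}\mu_2^{l-1}=k^{k-1}l^{l-1}F'G'$, equation \eqref{eq:MA} holds with $\kappa=k^{k+1}l^{l+1}$.

The functions $\rho_1^2/x$ and $\rho_2^2/y$ are analytic and positive on $[0,\infty)^2$. So $(x,y)\mapsto(\rho_1^2,\rho_2^2)$ extends to an analytic diffeomorphism of the closed quadrant, and $\partial\varphi/\partial(\rho_i^2)=\mu_i/\rho_i^2$ is analytic and positive there. On $\CC^m$ the form $\omega_\varphi$ is therefore smooth and nonnegative. It is positive because its volume form is a constant multiple of the Euclidean one. Finally, \eqref{eq:XY} and \eqref{eq:metric} give
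\begin{align}\label{eq:lip}
|\na\sqrt x|\le1,\qquad|\na\sqrt y|\le1.
\end{align}
Since $x+y$ is proper, the metric is complete.
\end{proof}

We call $\{x=0\}$ the \emph{axis}. The Killing field rotating the first cone has squared length $\varphi_{11}=\frac14|\na\mu_1|^2$. By \eqref{eq:phiij} and \eqref{eq:XY},
\begin{align}\label{eq:Theta}
\Theta:=\frac{\varphi_{11}}{\mu_1}=\frac1W\left((1+y)\frac{kX}x+x\,\frac{kY}{1+y}\right)\ \in\ \left[\frac{k}{(m-1)(1+x)},\,1\right],
\end{align}
and $\Theta=1$ on the axis.

The eikonal equation separates in these coordinates. The function
\[
b\ :=\ \frac12\int_0^x\sqrt{\frac{\xi}{X(\xi)}}\,d\xi+\frac12\int_0^y\sqrt{\frac{1+\xi}{Y(\xi)}}\,d\xi
\]
is continuous, and $|\na b|^2=(x+1+y)/W=1$ where $x,y>0$. On $\CC^m$ it is therefore $1$-Lipschitz, and its gradient curves are minimal geodesics. For $\ep>0$, let $\gamma_\ep$ be a gradient curve of $b$ starting at a point with $(x,y)=(\ep^2,1)$.

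\begin{lem}\label{lem:spread}
Let $\beta=\frac12\big(1+\sqrt{(m-1)/k}\big)$. There is a function $j(s)\asymp(1+s)^\beta$ such that
\[
\ep^{-1}\sqrt{\mu_1(\gamma_\ep(s))}\ \longrightarrow\ j(s)\quad\text{as }\ep\to0,
\]
locally uniformly in $s\in[0,\infty)$.
\end{lem}

\begin{proof}
Along $\gamma_\ep$ we have
\[
\dot x=\frac{2x\sqrt{X/x}}W,\qquad\dot y=\frac{2\sqrt{(1+y)Y}}W.
\]
The right-hand sides are bounded and smooth on $\{x\ge0,\,y\ge1\}$. So $(\ep^{-2}x,y)$ converges locally uniformly to the solution of
\[
\dot x_0=\frac{2x_0}{\sqrt k\,(1+y_0)},\qquad\dot y_0=2\sqrt{\frac{Y(y_0)}{1+y_0}},\qquad x_0(0)=y_0(0)=1.
\]
By \eqref{eq:XY}, $y_0\asymp1+s$. Also
\[
\frac{d\log x_0}{dy_0}\ =\ \frac1{\sqrt{k(1+y_0)Y(y_0)}}\ =\ \frac{2\beta-1}{y_0}+O(y_0^{-2}),
\]
so $x_0\asymp y_0^{2\beta-1}$. The lemma holds with $j^2=kx_0(1+y_0)$.
\end{proof}

\begin{remark}
In the notation of \eqref{eq:riccati}, the asymptotic exponents along the axis are $\beta$ with multiplicity $2k$, $\frac12$ with multiplicity $2l-2$, and $0$ with multiplicity one. Indeed $2k(\beta-\frac12)^2+\frac14=\frac14(2m-1)$.
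\end{remark}

\subsection{Screw-motion quotients}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Taking a product with $\RR$ does not change the regularity radius. So it suffices to treat $n=2m+1$ with $m\ge3$. Take $k=1$ and $l=m-1$, so that $\beta=\frac12(1+\sqrt{m-1})$.

Let $R_a$ be the rotation of the first coordinate of $(\CC^m,g_\varphi)$ through the angle $a$. For $\eta,h>0$, let $N$ be the quotient of $\CC^m\times\RR$ by the isometries
\[
(z,w)\ \mapsto\ (R_az,\,w+\eta a),\qquad a\in h\mathbb Z.
\]
The action is free and properly discontinuous, so $N$ is a complete Ricci-flat $n$-manifold. The function $b$ descends to a $1$-Lipschitz function on $N$. Hence the image $\gamma$ of $\gamma_\ep\times\{0\}$ is a ray.

The isometry with parameter $a$ moves $(z,0)$ by at least $\eta|a|$. As $a\to0$, it moves this point by $|a|\big(\sqrt{\varphi_{11}(z)+\eta^2}+o(1)\big)$. For fixed $z$ and $\eta$, the least displacement therefore tends to zero with $h$. Once half of it is smaller than the regularity radius of $\CC^m$ at $z$, this half equals both the injectivity radius and the regularity radius of $N$ at $[z,0]$. Thus
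\[
r([z,0])\ =\ \frac h2\left(\sqrt{\varphi_{11}(z)+\eta^2}+o(1)\right)\quad\text{as }h\to0.
\]

Suppose that $\alpha$ is admissible, with constant $c$. Apply \eqref{eq:admissible} to $\gamma|_{[0,2L]}$ at $s=1$, and let first $h\to0$, then $\eta\to0$, then $\ep\to0$. By \eqref{eq:Theta} and Lemma \ref{lem:spread}, $j(1)\ge cL^{-\alpha}j(L)$ for all $L\ge1$. Since $j(L)\asymp L^\beta$, this forces $\alpha\ge\beta$.
\end{proof}

\subsection{Resolving a conical singularity along the axis}

We now take the first cone to be $K_B^\times$, with $k\ge2$, and the second to be $\CC^l\setminus\{0\}$. Let $M^\circ$ be their product. The completion of $(M^\circ,g_\varphi)$ is singular along the axis, and we approximate it by complete smooth manifolds.

\begin{prop}\label{prop:resolve}
There are complete Ricci-flat K\"ahler metrics $\hat g_\delta$, $\delta\in(0,1)$, on $K_B\times\CC^l$ which converge to $g_\varphi$ in $C^\infty_{loc}(M^\circ)$ as $\delta\to0$.
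\end{prop}

The proof requires a curvature bound for the smooth model.

\begin{lem}\label{lem:bounded}
On $(\CC^m,g_\varphi)$, the curvature and all its covariant derivatives are bounded, and $|\na^i\mu_1|\le C_i(1+\mu_1)^{1/2}$ for all $i\ge1$.
\end{lem}

\begin{proof}
On $\{x,y>0\}$ use the orthonormal coframe consisting of
\[
\tfrac12\sqrt{W/X}\,dx,\quad\tfrac12\sqrt{W/Y}\,dy,\quad\sqrt{X/W}\,\sigma_1,\quad\sqrt{Y/W}\,\sigma_2,
\]
and $\sqrt{\mu_i}$ times a local orthonormal coframe of $B_i$. Since $\sigma_1+\sigma_2=W(k\theta_1+l\theta_2)$, we have
\[
d\sigma_1\ =\ \frac{dy\wedge(\sigma_1+\sigma_2)}W+\frac{2\mu_1\omega_{B_1}}x+\frac{2\mu_2\omega_{B_2}}{1+x},
\]
and a symmetric formula for $d\sigma_2$. By symmetry it is enough to compute over one point of $B_1\times B_2$. There, the structure functions of the coframe and their first derivatives along the dual frame are polynomials in
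\begin{align}\label{eq:list}
\sqrt{\frac XW},\quad\frac{X'}X,\quad\frac{X''}X,\quad\frac1x,\quad\frac1{1+x},\quad\frac1W,\quad\frac1{\sqrt{\mu_1}}
\end{align}
and the corresponding expressions in $y,Y,\mu_2$. By the structure equations, so is $|Rm|^2$.

Choose $c\in(0,\frac12)$ such that $X$ and $Y$ have no complex zeros in the punctured closed disc of radius $c$. All the expressions above are bounded for $x,y\ge c$, so the curvature is bounded in that region. They are also bounded, for every branch of the square roots, when $x$ is complex with $|x|=c$ and $y\ge c$ is real.

For fixed $y\ge c$, the formula for $|Rm|^2$ continues analytically along every path in $\{0<|x|\le c\}$. For small $x>0$ it agrees with a convergent power series in $x$, because the metric is real analytic and $U(k)\times U(l)$-invariant. So it is holomorphic on $\{|x|\le c\}$, and the maximum modulus principle bounds it for $0\le x\le c$, uniformly in $y\ge c$. The region $\{y\le c\le x\}$ is treated in the same way, and the remaining region is compact.

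As the metric is Ricci-flat, interior elliptic estimates on local covers bound all derivatives of the curvature. Next, $\na\mu_1=4\partial_{t_1}$, so \eqref{eq:MA} gives $\Delta\mu_1=4k$. By \eqref{eq:Theta}, $\sqrt{\mu_1}$ is $1$-Lipschitz, so $\mu_1$ oscillates by at most $C(1+\mu_1)^{1/2}$ on a unit ball. The interior estimates now bound the derivatives of $\mu_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resolve}]
We solve \eqref{eq:MA} for $B=\PP^{k-1}$ and transfer the solution to general $B$ at the end. Let $Z=K_{\PP^{k-1}}\times\CC^l$, and let $\Omega$ be the smooth positive volume form on $Z$ extending $\omega_\varphi^m$. In Steps 1--3, $\delta$ is fixed and constants may depend on it. A star denotes the Legendre transform.

\emph{\textbf{Step 1: A subsolution.}} For $\mu\ge\delta$ put
\[
v(\mu)=-\frac1k\int_\mu^\infty\log\left(1-\frac{\delta^k}{\nu^k}\right)d\nu,\qquad\text{so that}\quad v''(\mu)=\frac{\delta^k}{\mu(\mu^k-\delta^k)}.
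\]
This is the difference between the symplectic potentials of Calabi's metric on $K_B$ and of its cone. Since $k\ge2$, we have $0\le v\le v(\delta)=c_k\delta$ with $c_k<\infty$. Define
\begin{align}\label{eq:phidelta}
\varphi_\delta(t)\ :=\ \sup_{\mu_1>\delta,\ \mu_2>0}\big\{\mu\cdot t-\varphi^*(\mu)-v(\mu_1)\big\}\ \le\ \varphi(t).
\end{align}
Write $t^0=\na\varphi^*(\mu)$. The function in braces is concave, and it is critical at $\mu$ exactly when
\begin{align}\label{eq:shift}
e^{kt_1}=e^{kt_1^0}(1-\zeta),\qquad t_2=t_2^0,\qquad\text{where }\zeta:=\delta^k/\mu_1^k.
\end{align}
For fixed $e^{t_2^0}\ge0$, the function $\mu_1$ increases from $0$ to $\infty$ with $t_1^0$, with derivative $\Theta\mu_1>0$. Indeed, by \eqref{eq:coordinates}, $t_1^0\to\infty$ forces $x\to\infty$. So $\mu\mapsto(e^{kt_1},e^{t_2})$ is a diffeomorphism of $\{\mu_1\ge\delta,\,\mu_2\ge0\}$ onto the closed quadrant, and $\na\varphi_\delta(t)=\mu$.

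With respect to $e^{kt_1}$ and $e^{t_2}$, the partial derivatives of $\varphi_\delta-\delta t_1$ are $(\mu_1-\delta)/(ke^{kt_1})$ and $\mu_2/e^{t_2}$. Both are smooth on the closed quadrant. Hence
\[
\omega_\delta\ :=\ \ddb\varphi_\delta\ =\ \delta\omega_B+\ddb(\varphi_\delta-\delta t_1)
\]
extends smoothly to $Z$.

In this step and the next, regard $x,y,\Theta$ and $\varphi_{ij}$ as functions of $\mu$. Adding $v$ to $\varphi^*$ multiplies its Hessian determinant by $1+v''\varphi_{11}=1+\Theta\zeta/(1-\zeta)$. Together with \eqref{eq:MA} and \eqref{eq:shift}, this gives
\begin{align}\label{eq:f}
e^f\omega_\delta^m=\Omega,\qquad e^f=1-(1-\Theta)\zeta.
\end{align}
By \eqref{eq:Theta}, $f\le0$. Also $f$ is bounded below: $\Theta$ has a positive lower bound where $\mu_1\le4\delta$, and $\zeta\le4^{-k}$ elsewhere. In particular, $\omega_\delta$ is a K\"ahler form on $Z$. Let $g_\delta$ be its metric.

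\emph{\textbf{Step 2: Bounded geometry.}} We check the hypotheses of Theorem \ref{thm:CY} for $g_\delta$ and $f$. It suffices to prove the bounds away from the zero section. Identify this part of $Z$ with $\{\mu_1>\delta\}\subset\CC^m/\mathbb Z_k$ by preserving $\mu$ and the points of the two links. Then \eqref{eq:ansatz} gives
\begin{align}\label{eq:gdelta}
g_\delta\ =\ g_\varphi+\frac{v''}4\,d\mu_1^2-\frac{v''}{4(1+v''\varphi_{11})}\,(Jd\mu_1)^2,
\end{align}
where $J$ is the complex structure of $g_\varphi$. The estimates \eqref{eq:lip} remain valid for $g_\delta$, and $x+y$ is proper on $Z$. So $g_\delta$ is complete.

On $\{\mu_1\ge2\delta\}$ we have $v''\varphi_{11}\le1$ and $v^{(i+2)}=O(\mu_1^{-k-1-i})$. By Lemma \ref{lem:bounded}, $g_\delta$ is uniformly equivalent to $g_\varphi$ there, and all its $g_\varphi$-covariant derivatives are bounded. This bounds its curvature and the derivatives of its curvature in that region.

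On $\{\mu_1\le3\delta\}$ we describe $g_\delta$ as a K\"ahler quotient. Let $\Sigma$ be the disc with metric
\[
\tfrac14v''(\nu)\,d\nu^2+v''(\nu)^{-1}d\vartheta^2,\qquad\nu\in[\delta,4\delta],\quad\vartheta\in\RR/\tfrac{2\pi}k\mathbb Z.
\]
It is smooth at its center $\nu=\delta$, since $1/v''$ vanishes there with derivative $k$. Take the hypersurface $\{\mu_1=\nu\}$ in $(\CC^m/\mathbb Z_k)\times\Sigma$, and divide by the free circle action which rotates $\CC^k$ and $\vartheta$ in opposite directions. The quotient metric is \eqref{eq:gdelta}. The gradient of $\mu_1-\nu$ and the generator of the action have lengths bounded below, by \eqref{eq:Theta}. They are bounded with all derivatives, by Lemma \ref{lem:bounded}. The Gauss and O'Neill formulas therefore bound the curvature of $g_\delta$ and all its derivatives.

In both regions $f$ has bounded derivatives, by \eqref{eq:f} and the formula $\Theta=|\na\mu_1|_{g_\varphi}^2/4\mu_1$.

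\emph{\textbf{Step 3: The uniform estimate.}} Let $\psi$ be the solution given by Theorem \ref{thm:CY} for $(Z,\omega_\delta)$, $f$ and $\ep$. By uniqueness it is $U(k)\times U(l)$-invariant, so $\Phi:=\varphi_\delta+\psi$ is a strictly convex function of $t$. We claim that
\begin{align}\label{eq:C0}
\varphi_\delta\le\Phi\le\varphi\qquad\text{and}\qquad0\le\psi\le c_k\delta.
\end{align}
The Omori-Yau maximum principle gives points at which $\psi\to\inf\psi$ and $\Hess\psi\ge-o(1)$. At these points $f+\ep\psi\ge-o(1)$. Since $f\le0$, we get $\psi\ge0$.

Next regard $w(t)=\Phi(t)-\varphi(t)$ as a function on $\{\rho_1>0\}\subset\CC^m$, with $t_i=\log\rho_i^2$. By \eqref{eq:phidelta}, $w\le\psi$, so $w$ is bounded above. Near each point of the axis, $w=\delta t_1+O(1)\to-\infty$. We have $(\omega_\varphi+\ddb w)^m=e^{\ep\psi}\omega_\varphi^m$, so the arithmetic-geometric mean inequality gives
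\[
\tfrac14\Delta_{g_\varphi}w\ \ge\ \ep\psi\ \ge\ \ep w.
\]
Compose $w$ with a smooth nondecreasing function that is constant on $(-\infty,-1]$ and is the identity on $[0,\infty)$. The Omori-Yau principle on the complete manifold $(\CC^m,g_\varphi)$, applied to this composition, excludes $\sup w>0$. Hence $\Phi\le\varphi$, and so $\Phi^*\ge\varphi^*$.

Since $\Phi-\varphi_\delta$ is bounded, the two functions have the same gradient image $\{\mu_1>\delta,\,\mu_2>0\}$. For $\mu=\na\Phi(t)$ we conclude that
\[
\Phi(t)=\mu\cdot t-\Phi^*(\mu)\le\mu\cdot t-\varphi^*(\mu)\le\varphi_\delta(t)+v(\mu_1).
\]
This proves \eqref{eq:C0}.

\emph{\textbf{Step 4: Passing to the limit.}} The bound \eqref{eq:C0} is independent of $\ep$. By Theorem \ref{thm:CY}, a subsequence converges as $\ep\to0$ to a solution $\Phi_\delta$ of \eqref{eq:MA} with $\varphi_\delta\le\Phi_\delta\le\varphi$. Its metric is smooth on $Z$ and uniformly equivalent to $g_\delta$. By invariance, $\Phi_\delta-\delta t_1$ is a smooth function of $(e^{kt_1},e^{t_2})\in[0,\infty)^2$.

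For general $B$, the same function therefore defines a smooth nonnegative closed $(1,1)$-form on $K_B\times\CC^l$. By \eqref{eq:MA} this form is positive and Ricci-flat. Call its metric $\hat g_\delta$. By \eqref{eq:ansatz}, the length of the gradient of a function of $t$ does not depend on $B$. The proper function $\sqrt{1+x+y}$ of Step 2 thus has bounded gradient for $\hat g_\delta$, and $\hat g_\delta$ is complete.

Finally, \eqref{eq:phidelta} shows that $\varphi_\delta(t)\ge\varphi(t)-c_k\delta$ whenever $\partial_{t_1}\varphi(t)>\delta$. So $\Phi_\delta\to\varphi$ locally uniformly as $\delta\to0$. These potentials solve the same complex Monge-Amp\`ere equation, and Savin's theorem improves the convergence to $C^\infty_{loc}$.
\end{proof}

\subsection{Growth of curvature along minimal geodesics}

The convergence in Proposition \ref{prop:resolve} gives no control near the zero section, so we must rule out shortcuts through it. We use a volume argument of Gromov, as in \cite[Section 3]{CC}.

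\begin{lem}\label{lem:geodesics}
Fix $\ep>0$ and $L\ge1$. There are $\delta_i\to0$ and unit speed minimal geodesics of $\hat g_{\delta_i}$, defined on $[0,2L]$, which converge uniformly to $\gamma_\ep|_{[0,2L]}$.
\end{lem}

\begin{proof}
Let $p=\gamma_\ep(0)$, and fix $d_0>0$ such that the $g_\varphi$-ball $B(p,2d_0)$ is relatively compact in $M^\circ$. For small $a>0$, let $U$ be the $g_\varphi$-ball of radius $a$ about $\gamma_\ep(3L)$. Put $R=(\ep+1+10L)^2$ and consider the compact set
\[
V_\eta\ =\ \{\eta\le x\le R,\ \eta\le y\le R\}\ \subset\ M^\circ,
\]
where $x,y$ are the coordinates of $g_\varphi$. For small $\eta$, its interior contains $B(p,2d_0)$, $U$ and $\gamma_\ep([0,3L])$. Let $S_\eta$ be the union of its faces $\{x=\eta\}$ and $\{y=\eta\}$. By \eqref{eq:metric}, $S_\eta$ has area $O(\eta^{k-1/2}+\eta^{l-1/2})$.

Fix $\eta$ and let $\delta$ be small, so that $\hat g_\delta$ is close to $g_\varphi$ on $V_\eta$. A minimal $\hat g_\delta$-geodesic from $p$ to a point of $U$ has length at most $4L$. If it meets $\partial V_\eta$, then by \eqref{eq:lip} it first does so in $S_\eta$, and at a time at least $d_0$. Let $U'\subset U$ be the set of endpoints of such geodesics. Bishop's comparison in polar coordinates about $p$ gives, for the metric $\hat g_\delta$,
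\[
\Vol(U')\ \le\ 4L\,(4L/d_0)^{2m-1}\operatorname{Area}(S_\eta).
\]
So $U'\ne U$ if first $\eta$ and then $\delta$ are small enough. There is then a minimal $\hat g_\delta$-geodesic from $p$ to a point of $U$ which stays in $V_\eta$.

As $\delta\to0$, a subsequence of these geodesics converges to a unit speed $g_\varphi$-geodesic $\sigma$ from $p$ to $\overline U$, of length at most $3L+a$. The function $b$ increases by at least $3L-a$ along $\sigma$. Hence
\[
\int|\dot\sigma-\na b|^2\ =\ 2\int\big(1-\langle\dot\sigma,\na b\rangle\big)\ \le\ 4a.
\]
Since $\na b$ is smooth near $\gamma_\ep$, Gronwall's inequality shows that $\sigma\to\gamma_\ep$ uniformly on $[0,2L]$ as $a\to0$. A diagonal sequence proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
Take $k=3$, $l=m-3\ge2$ and $B=\PP^1\times\PP^1$. The cone $K_B^\times$ is not flat, because $B$ does not have constant holomorphic sectional curvature. Its link is homogeneous, so $|Rm|=c_0\rho_1^{-2}$ on the cone for some $c_0>0$.

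Fix $L\ge1$. By Lemma \ref{lem:model}, near the axis
\[
\varphi\ =\ a_0(\rho_2^2)+a_1(\rho_2^2)\rho_1^2+\rho_1^4\,a_2(\rho_1^2,\rho_2^2)
\]
with smooth functions $a_i$. Here $a_1>0$ and $\mu_1=a_1\rho_1^2+O(\rho_1^4)$. The form $\ddb a_0$ is positive on $\CC^l$, since it is the restriction to the axis of the smooth K\"ahler form on $\CC^m$.

Let $s\in[1,L]$ and put $\lambda_s=\sqrt{\mu_1(\gamma_\ep(s))}$, which tends to zero with $\ep$. Dilate the cone about its vertex, and $\CC^l$ about the second component of $\gamma_\ep(s)$, by the factor $\lambda_s^{-1}$. The expansion shows that the ball of radius $\frac12$ about $\gamma_\ep(s)$ in $\lambda_s^{-2}g_\varphi$ converges smoothly as $\ep\to0$, uniformly in $s$. The limit is a ball in the Riemannian product of the cone with flat $\CC^l$, centered at distance $1$ from the singular set.

Thus, for small $\ep$, we have $|Rm|(\gamma_\ep(s))\ge c\lambda_s^{-2}$. Moreover, the ball of radius $c\lambda_L$ about $\gamma_\ep(L)$ is relatively compact in $M^\circ$ and has bounded geometry at that scale. Here $c=c(m)>0$ is determined by the limit, so it does not depend on $L$. By Lemma \ref{lem:spread} we may also assume that $\lambda_L/\lambda_s\ge c(L/s)^\beta$ on $[1,L]$.

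Fix such an $\ep$. Let $\gamma$ be the minimal geodesic of $\hat g_{\delta_i}$ given by Lemma \ref{lem:geodesics}, with $i$ large. By smooth convergence, after decreasing $c$,
\[
|Rm|(\gamma(s))\ge c\lambda_s^{-2}\quad\text{for }s\in[1,L],\qquad r(\gamma(L))\ge c\lambda_L.
\]
These inequalities give the curvature bound of the theorem. Finally, $r(\gamma(L))\le|Rm|(\gamma(L))^{-1/2}\le c^{-1/2}\lambda_L$, which is at most $1$ if $\ep$ was chosen small enough.
\end{proof}

\section{Discussion}

Theorems \ref{thm:lower} and \ref{thm:upper} place $\alpha_n$ between constant multiples of $\sqrt n$ and $n$, and we do not know its true order. Equation \eqref{eq:riccati} limits power-law spreading of geodesics to the exponent $\frac12(1+\sqrt{n-1})$. A lower bound of larger order would therefore need a different mechanism, such as a region of high curvature whose own size changes along the geodesic.

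The conjecture remains open in dimensions $4$, $5$ and $6$. The metric of Section 4.1 on $\CC^3$ already has superlinearly spreading rays, and a suitable resolution of $\CC^3/\mathbb Z_2$ is a natural candidate in dimension $6$.

In our examples $r(\gamma(L))/L$ is small, and we obtain no uniform lower bound for $L^{-n}\Vol B(\gamma(L),L)$. It would be interesting to know whether linear decay holds when the constant in \eqref{eq:admissible} is allowed to depend on such a bound.

\end{document}
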